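\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }{\end{trivlist}}
\newenvironment{exs}{\begin{trivlist}\item[]{\bf Examples:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\x}{\mathbf x}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
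\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Stable bundles and local polyvector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $M$ be the moduli space of stable $G$-bundles on a curve $C$ of genus $g$. Its symmetric tensor fields are the Hamiltonians of the integrable system of \cite{H1}, but much less is known about tensors of any other type. This paper describes all the contravariant tensor fields, and the higher cohomology as well, for every simple group. The curve is assumed to be general, of genus large compared with the degree.

A cotangent vector to $M$ is a Higgs field $\Phi\in H^0(C,\ad\otimes K)$. In \cite{H2} Hitchin evaluated a primitive invariant $d$-form of the Lie algebra $\g$ on $d$ Higgs fields, and so obtained a map
\begin{equation}\label{hit}
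H^1(C,K^{1-d})\rightarrow H^0(M,\Lambda^dT).
\end{equation}
We call the algebra generated by the images {\it Hitchin's algebra}. He showed that its elements commute under the Schouten--Nijenhuis bracket, and that moduli spaces of vector bundles of coprime rank and degree have no bivector fields when $g>4$. He also asked whether his algebra contains every polyvector field. The Verlinde formula excludes this, but for the fields which depend only on the adjoint bundle he left the matter open.

The construction has an evident extension. Fix a point $x\in C$ with coordinate $z$. Any alternating form on $\g[[z]]dz$ which involves finitely many Taylor coefficients and is invariant under $G[[z]]$ can be evaluated on the expansions of Higgs fields at $x$. We call the resulting polyvector field {\it local}. In the same way the higher cohomology of the group $G[[z]]$ gives local classes in $H^q(M,T^{\otimes p})$. This raises three questions:
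\begin{itemize}
\item Is every class local?
\item Do arbitrary polyvector fields Schouten-commute?
\item Are there local fields outside Hitchin's algebra?
\end{itemize}

Our main result, Theorem \ref{main}, answers the first. For fixed $G,p,q$ and a general curve of large genus, every class in $H^q(M,T^{\otimes p})$ is local, at any one point we care to choose. The group is dual to the space of sections of a universal coherent sheaf on $C^p$, and the dimension of each of its symmetry types is a polynomial in $g$. This applies in particular to the groups $H^q(M,\Lambda^pT)$, which make up the Hochschild cohomology of $M$. In the same range it follows that the answer to the second question is yes. It also follows that, in degrees divisible by three, products of Hitchin's trivector fields fill out all but a fraction $O(1/g)$ of the space of polyvector fields.

The answer to the third question is also yes. Theorem \ref{new} shows that for a classical group of large dimension $N$, on every curve of genus at least $4N+3$, there are $e^{2N/5}$ local fields of degree at most $4N$ which are independent modulo Hitchin's algebra. So his algebra fails to be complete in a degree which does not grow with the genus, and the main theorem cannot be stated without the larger class of fields. There is no such phenomenon for symmetric tensors, where the invariants of $G[[z]]$ are generated by derivatives of invariant polynomials \cite{RT}, \cite{BD}.

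The cohomology of $T$ itself goes back to Narasimhan and Ramanan \cite{NR}. That of $\Sym^pT$ on the moduli stack was found by Frenkel and Teleman \cite{FT}, using Teleman's theorem \cite{T} and the calculation of the cohomology of $G[[z]]$ with symmetric coefficients in \cite{FGT}. We owe to these papers the reduction to formal discs and to sheaves on powers of the curve. For other types of symmetry there is no comparable calculation, and the point of our argument is that it does not need one. We show that the sheaves which arise are built from finitely many line bundles on partial diagonals, by a recipe which is the same for all curves. A theorem of Kouvidakis \cite{Kou} then makes Kodaira vanishing available. The new fields come from spinors for a local version of the orthogonal bundles of \cite{H2}, and we count them with the Verlinde formula. Other cases of the invariant theory of arc groups with odd variables are studied in \cite{LSS}.

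We obtain no explicit bound on the genus in Theorem \ref{main}, and the theorem does not cover special curves such as hyperelliptic ones. Nor do we address the conjecture of \cite{H2} on the principal three-dimensional subgroup, for which see \cite{BK}, \cite{H3}, \cite{J}.

\section{Local polyvector fields}
\subsection{The construction}
Let $G$ be a simple, simply connected complex group and $C$ a smooth connected projective curve of genus $g\ge2$. We write $\cM$ for the stack of $G$-bundles on $C$. When $G=SL(n)$ we also allow $\cM$ to be the stack of rank $n$ vector bundles with any fixed determinant $\xi$. Let $M$ be the smooth variety parametrizing stable bundles whose automorphisms are all central. For coprime rank and degree this is the usual compact moduli space. Cohomology is always algebraic, $\ad$ denotes the adjoint bundle, and $\Sigma_p$ is the symmetric group.

Let $B$ be the invariant form on $\g$ for which long roots have square length $2$. The space of polar parts
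$$\cP=\g((z))/\g[[z]]$$
is a rational representation of $G[[z]]$. By $B$ and the residue it is the continuous dual of $\g[[z]]dz$. Put
$$A^{p,q}=H^q(G[[z]],\cP^{\otimes p}).$$

Choose $x\in C$ and a formal coordinate $z$ there, and trivialize $\xi$ on the formal disc if it is present. The trivializations of a bundle on this disc form a principal $G[[z]]$-bundle over $\cM$. The vector bundle associated to $\cP$ consists of polar parts at $x$ of sections of $\ad$, and each polar part has a class in $H^1(C,\ad)$, which is the tangent space. We obtain a $\Sigma_p$-equivariant map
$$\lambda_x:A^{p,q}\rightarrow H^q(M,T^{\otimes p})$$
compatible with products. Its image consists of the {\it local classes}.

\begin{exs}

\noindent 1. An invariant $v\in\Lambda^p\cP$ gives the polyvector field whose value on $\Phi_1,\dots,\Phi_p$ is $v$ applied to their Taylor series at $x$.

\noindent 2. A primitive form $\sigma$ of degree $d$, applied to the constant terms, is such an invariant. Then $\lambda_x(\sigma)$ is the image under (\ref{hit}) of evaluation at $x$, regarded as an element of $H^0(C,K^d)^*=H^1(C,K^{1-d})$. Evaluations span this space, so Hitchin's algebra is generated by the $\lambda_x(\sigma)$ as $x$ and $\sigma$ vary.
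\end{exs}

\subsection{The moduli stack}\label{stack}
The tangent complex of $\cM$ is $\TT=R\Gamma(C,\ad)[1]$. It is locally a complex of vector bundles in degrees $-1$ and $0$. The bundle of polar parts maps to $\TT$, so $\lambda_x$ factors through $H^q(\cM,\TT^{\otimes p})$.

\begin{prp}\label{compare}
The complement in $\cM$ of the bundles parametrized by $M$ has codimension at least $g-1$. If $g\ge p+q+3$, restriction is an isomorphism $H^q(\cM,\TT^{\otimes p})\cong H^q(M,T^{\otimes p})$.
\end{prp}
\begin{prf}
The stack $\cM$ is smooth of dimension $(g-1)\dim G$. A bundle which is not stable reduces to a proper parabolic subgroup $H$ in such a way that the adjoint bundle of the reduction has degree at least zero. A stable bundle with a non-central automorphism reduces to the centralizer $H$ of a non-central element of finite order, and here that degree is zero. By Riemann--Roch these reductions form countably many families of dimension at most $(g-1)\dim H$, which gives the first statement.

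It follows that the cohomology of $\TT^{\otimes p}$ with supports in the complement vanishes in degrees less than $g-1-p$. The open substack is a gerbe over $M$ for the finite centre of $G$, which acts trivially on $\TT$, so it has the same cohomology as $M$.
\end{prf}

The Harder--Narasimhan stratification provides quasi-compact open substacks of $\cM$ whose complements have arbitrarily large codimension. Cohomology of vector bundles in any given degree can therefore be computed on one such substack. Hence it commutes with direct limits and satisfies base change, and we use this without further comment.

The main input is the level zero case of Teleman's Borel--Weil--Bott theorem \cite{T} (see also \cite{FGT}, \cite{FT}):
\begin{quote}
{\it If $D\subset C$ is finite and non-empty, then the stack of $G$-bundles trivialized on the formal neighbourhood of $D$ has $H^0(\cO)=\C$ and $H^i(\cO)=0$ for $i>0$.}
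\end{quote}
The same holds with determinant $\xi$. Indeed, write $\xi=\eta^n(dy)$ with $y\in D$. Regluing at $y$ by a loop whose determinant is a suitable power of $z$, and tensoring with $\eta^{-1}$, identifies the two stacks of trivialized bundles. By descent we conclude that for any rational representation $V$ of $G_D=\prod_{y\in D}G[[z_y]]$, pull-back is an isomorphism
\begin{equation}\label{tel}
H^*(G_D,V)\cong H^*(\cM,V),
\end{equation}
where on the right $V$ stands for the associated bundle.

\section{Natural sheaves on powers of a curve}
\subsection{A filtration}
In this section $X$ and $Y$ denote smooth quasi-projective curves, not necessarily connected, and $p\ge1$ is fixed. For an \'etale map $f:X\rightarrow Y$ let
$$U_f=\{(x_1,\dots,x_p)\in X^p: f(x_i)=f(x_j)\Rightarrow x_i=x_j\}.$$
This is an open set. A {\it natural sheaf} $\cF$ consists of a quasi-coherent sheaf $\cF_X$ on $X^p$ for every $X$, together with isomorphisms $(f^p)^*\cF_Y\cong\cF_X$ over $U_f$, compatible with composition. It is {\it symmetric} if it has a compatible action of $\Sigma_p$. Natural sheaves form an abelian category. The definition is modelled on the factorization structures of \cite{BD2}.

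Every point of $X^p$ lies in $U_f$ for some \'etale map $f$ from an open subset of $X$ to $\A^1$. Moreover $f$ can be chosen to take it to any prescribed point of $\A^p$ with the same coincidences among its coordinates. Consequently coherence and exactness can be tested for $X=\A^1$, and ascending chains of natural subsheaves of a coherent natural sheaf terminate. Likewise an exponent supplied by the Artin--Rees lemma for $\A^1$ works for every curve.

A partition $\pi$ of $\{1,\dots,p\}$ into $k$ blocks defines a partial diagonal $\Delta_\pi\cong X^k$, with ideal sheaf $I_\pi$. Let $U_\pi\subset X^p$ be the open set where coordinates in different blocks are distinct, and put $\Delta_\pi^\circ=\Delta_\pi\cap U_\pi$. This is the complement in $X^k$ of the divisor $\delta=\sum_{i<j}\Delta_{ij}$. For $a\in\Z^k$ we have on $\Delta_\pi$ the natural line bundle
$$K^a=K^{a_1}\boxtimes\dots\boxtimes K^{a_k}.$$

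Natural sheaves on the open sets $U_\pi$ are defined in the same way, and among these $K^a|_{\Delta_\pi^\circ}$ is a simple object, since the support of a natural quotient is empty or all of $\Delta_\pi^\circ$. A natural map $K^a\rightarrow K^{a'}$ over $\Delta^\circ_\pi$ is zero if $a\ne a'$ and is a constant if $a=a'$. To see this, take for $X$ a disjoint union of $k$ affine lines, and apply affine transformations to the components separately.

We say that a coherent natural sheaf $\cF$ is {\it positive} if, for all $\pi$ and $m$, the restriction of $\cF/I_\pi^m\cF$ to $U_\pi$ has a finite natural filtration whose quotients are of the form $K^a$ with every $a_i\ge2$. Natural quotients of a positive sheaf are clearly positive. So are natural subsheaves $\cF'\subset\cF$, because by Artin--Rees $\cF'/I_\pi^m\cF'$ is a subquotient of $\cF/I_\pi^{m'}\cF$ for large $m'$.

\begin{prp}\label{filt}
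A positive symmetric sheaf has a finite filtration by symmetric natural subsheaves in which each quotient is a direct sum of line bundles $K^a(-b\delta)$ on partial diagonals, with $b\ge0$ and every $a_i\ge2$. The group $\Sigma_p$ acts on each quotient by permuting the factors of these line bundles, followed by a constant matrix.
\end{prp}
\begin{prf}
Suppose $\cF\ne0$. Associated subvarieties are preserved by \'etale pull-back. The union of those of a given dimension for $\cF_{\A^1}$ is therefore a union of strata $\Delta^\circ_\pi$, so each of them is a partial diagonal. Choose one, $\Delta_\pi$, and let $\cF'\subset\cF$ be the subsheaf annihilated by $I_\pi$. It is positive and its restriction to $\Delta_\pi^\circ$ is non-zero. The sum of the simple natural subsheaves of this restriction is thus a non-zero finite direct sum $\mathcal S$ of bundles $K^a$ with all $a_i\ge2$. We regard $\mathcal S$ as a vector bundle on the whole of $\Delta_\pi$.

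Let $I_\delta$ be the ideal of $\delta$ in $\Delta_\pi$. By Artin--Rees, for large $c$ the natural subsheaf $I_\delta^c\cF'$ has no sections supported on $\delta$, and it agrees with $\cF'$ away from $\delta$. When $X=\A^1$ the inclusion over $\Delta_\pi^\circ$ extends, for large $b$, to a map
$$\mathcal S(-b\delta)\rightarrow I_\delta^c\cF'\subset\cF.$$
Such an extension is unique. Its pull-backs by \'etale maps therefore glue, and define a natural map for every $X$. It is injective because its source is locally free on $\Delta_\pi$, and its image is preserved by the stabilizer of $\pi$.

Now take the sum of the images over the $\Sigma_p$-orbit of $\pi$. This sum is direct, since the summands have different associated subvarieties. The group acts on it in the way stated, by our description of natural maps between the $K^a$. The quotient of $\cF$ by this subsheaf is again positive and symmetric, and we repeat the argument. The process stops by the ascending chain condition.
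\end{prf}

What matters here is that the finite list of integers $a_i$ and $b$ is independent of the curve.

\subsection{A family of complexes}
Let $\bar G$ be the adjoint group and $D\subset X^p\times X$ the universal divisor $x_1+\dots+x_p$. For each $m$, maps from $mD$ to $\bar G$ form a smooth affine group scheme over $X^p$. Let $\cG$ be the inverse limit. Its fibre at $(x_1,\dots,x_p)$ is a product of groups $\bar G[[z]]$, one for each distinct point. It acts on $\g^{\otimes p}$ by evaluation at $x_i$ on the $i$th factor. Let $\cR$ be the standard complex computing its cohomology, so that
$$\cR^j=\cO(\cG)^{\otimes j}\otimes\g^{\otimes p},\qquad j\ge0.$$
The terms are flat over $X^p$, and the fibres of $\cR$ compute the cohomology of the fibres of $\cG$. Over $U_f$, an \'etale map $f$ identifies the divisors $mD$ for $X$ and $Y$. Thus $\cR$ is a complex of symmetric natural sheaves.

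\begin{prp}\label{perfect}
For $X=C$, the complex $\cR$ is quasi-isomorphic to the derived direct image of $\ad^{\boxtimes p}$ under $\cM\times C^p\rightarrow C^p$. For every $X$ it is a perfect complex.
\end{prp}
\begin{prf}
Restricting the universal adjoint bundle to the formal neighbourhood of $D$ gives a principal $\cG$-bundle on $\cM\times C^p$, to which $\ad^{\boxtimes p}$ is associated. This gives a map from $\cR$ to the direct image. On the derived fibre at a closed point it is the isomorphism (\ref{tel}), since dividing by the finite centre does not affect cohomology. The same is true at any other point of the scheme $C^p$, because the algebraic closure of the residue field is isomorphic to $\C$. A complex with quasi-coherent cohomology on a noetherian scheme is acyclic if all its derived fibres vanish, so the map is a quasi-isomorphism.

Given $j$, choose $C$ of genus greater than $j+2$. By the first part of Proposition \ref{compare}, the $j$th direct image is unchanged if we replace $\cM$ by its semistable locus. That locus has a projective good quotient \cite{Ram}, so the direct image is coherent. By naturality and \'etale descent the $j$th cohomology sheaf of $\cR$ is then coherent for $\A^1$, and hence for every curve.

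Finally, each irreducible representation of $G$ occurs at most once in the Lie algebra cohomology $H^*(z\g[z])$, by \cite{GL}. So for a finite-dimensional representation $V$ of $G$ the groups $H^j(G[[z]],V)=(H^j(z\g[z])\otimes V)^G$ vanish for large $j$. The fibres of $\cR$ thus have cohomology in a bounded range of degrees, and by Nakayama's lemma so does $\cR$.
\end{prf}

We can now dualize. Put
$$\cD=R\mathcal Hom(\cR,K^{\boxtimes p}),\qquad \cH_{p,q}=H^{-q}(\cD).$$
The cohomology sheaves $\cH_{p,q}$ are coherent, symmetric and natural. They depend only on $\g$, and for given $p$ finitely many are non-zero. The fibres of $\cR$ have no cohomology in negative degrees, so $\cH_{p,q}=0$ for $q<0$.

\begin{prp}\label{pos}
The sheaves $\cH_{p,q}$ are positive.
\end{prp}
\begin{prf}
1. Consider first the complex on $X$ which computes the cohomology of the arc group at a single moving point, with coefficients in $\g^{\otimes s}$. It is the restriction to the small diagonal of the complex $\cR$ on $X^s$, so it has coherent cohomology.

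Let $\mathfrak m$ be the maximal ideal of the moving formal disc. The arc group is the semidirect product of $\bar G$ and $\exp(\g\otimes\mathfrak m)$, so its algebra of functions is $\cO(\bar G)\otimes\Sym(\g^*\otimes\mathfrak m^*)$. The continuous dual $\mathfrak m^*$ has an increasing natural filtration with quotients $K^{-1},K^{-2},\dots$. Hence the cohomology sheaves have finite natural filtrations with quotients $K^{-d}$, $d\ge0$. In particular they are locally free.

The complex for the constant group $\bar G$ is a direct summand and accounts for all the terms with $d=0$. Its cohomology is $(\g^{\otimes s})^G$, which vanishes for $s=1$. So in every case $s+d\ge2$.

\vskip .25cm
\noindent 2. Let $\pi$ have blocks of sizes $s_1,\dots,s_k$. On $\Delta_\pi^\circ$ the complex $\cR$ is quasi-isomorphic to the external tensor product of $k$ complexes of the kind just considered. The cohomology sheaves of the derived restriction of $\cD$ to $\Delta_\pi^\circ$ are therefore filtered by bundles $K^a$ with $a_i=s_i+d_i\ge2$. The conormal bundle of $\Delta_\pi$ is a direct sum of canonical bundles of the factors. So, over $U_\pi$, the cohomology sheaves of $\cD\otimes^L\cO/I_\pi^m$ are also filtered by bundles $K^a$ with all $a_i\ge2$.

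Represent $\cD$ locally by a finite complex of vector bundles. By Artin--Rees, for given $m$ and large $m'$ the kernel of the natural map
$$\cH_{p,q}\rightarrow H^{-q}(\cD\otimes^L\cO/I_\pi^{m'})$$
is contained in $I_\pi^m\cH_{p,q}$. Thus $\cH_{p,q}/I_\pi^m\cH_{p,q}$ is a natural subquotient of the right hand side, and has a filtration of the required form.
\end{prf}

\section{A vanishing theorem}
The generality we need from the curve is measured by one number,
$$\varepsilon(C)=\sup\{t:K_1+K_2-t\Delta\mbox{ is nef on }C\times C\},$$
where $K_i$ is the canonical class of the $i$th factor. For $0\le t<\varepsilon(C)$ this class is ample, so the condition $\varepsilon(C)>t$ is Zariski open in moduli. Kouvidakis \cite{Kou} (see also \cite{Ross}) proved that on a very general curve $(s+1)(f_1+f_2)-\Delta$ is nef for $s=g/\lfloor\sqrt g\rfloor$, where $f_1,f_2$ are the classes of the fibres. This gives
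$$\varepsilon(C)\ge\frac{2g-2}{1+g/\lfloor\sqrt g\rfloor}\sim2\sqrt g.$$
So any fixed lower bound on $\varepsilon(C)$ holds for a general curve of large genus. It also holds for every smooth plane curve of large degree $d$. Indeed $\Delta$ is then cut out by sections of $\cO(1)\boxtimes\cO(1)$, so that $\varepsilon(C)\ge d-3$. In the other direction, a nef class has non-negative square, which gives $\varepsilon(C)^2\le4(g-1)$. Hence $g$ is large whenever $\varepsilon(C)$ is.

\begin{prp}\label{van}
Let $\cF$ be a positive symmetric sheaf and $m\ge0$. If $\varepsilon(C)$ is large enough in terms of $\cF$ and $m$, then
$$H^i\bigl(C^p,\cF\otimes(\cO(-m_1x)\boxtimes\dots\boxtimes\cO(-m_px))\bigr)=0$$
for all $i>0$, all $x\in C$ and all $m_j$ with $0\le m_j\le m$.
\end{prp}
\begin{prf}
By Proposition \ref{filt} it is enough to treat finitely many line bundles $K^a(-b\delta)$ on $C^k$, twisted by $\cO(-n_ix)$ on the $i$th factor, where $n_i\le pm$. Subtracting the canonical class of $C^k$ leaves
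$$\sum_i\left((a_i-\tfrac32)K_i-n_if_i\right)+\Bigl(\tfrac12\sum_iK_i-b\delta\Bigr).$$
Since $a_i\ge2$, the first sum is ample when $g-1>pm$. The second term is nef if $k=1$. If $k>1$ it equals
$$\frac1{2(k-1)}\sum_{i<j}\bigl(K_i+K_j-2b(k-1)\Delta_{ij}\bigr),$$
which is nef when $\varepsilon(C)\ge2b(k-1)$. The result follows from the Kodaira vanishing theorem.
\end{prf}

We come now to the main result.

\begin{thm}\label{main}
Fix $G$, $p\ge1$ and $q\ge0$. For every curve with $\varepsilon(C)$ sufficiently large, and in particular for a general curve of large genus, the following hold.

\noindent {\rm (i)} There is a $\Sigma_p$-equivariant isomorphism $H^q(M,T^{\otimes p})^*\cong H^0(C^p,\cH_{p,q})$.

\noindent {\rm (ii)} For every $x\in C$ the map $\lambda_x:A^{p,q}\rightarrow H^q(M,T^{\otimes p})$ is surjective.

\noindent {\rm (iii)} For each Schur functor $\mathbb S$ of degree $p$, the dimension of $H^q(M,\mathbb S T)$ is given by a polynomial in $g$ which depends only on $\g$, $\mathbb S$ and $q$.

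\noindent Moreover, given a finite-dimensional subspace $V\subset A^{p,q}$, the map $\lambda_x$ is injective on $V$ once $\varepsilon(C)$ is large enough.
\end{thm}
\begin{prf}
1. By Proposition \ref{compare} we may work on the stack. The K\"unneth formula and Proposition \ref{perfect} give
\begin{equation}\label{kun}
R\Gamma(\cM,\TT^{\otimes p})\cong R\Gamma(C^p,\cR)[p],
\end{equation}
and by Serre duality the dual of this complex is $R\Gamma(C^p,\cD)$. The identification is equivariant: the sign character arising from the $p$ shifts cancels the one by which the canonical bundle of $C^p$ differs from $K^{\boxtimes p}$. So there is a spectral sequence
$$H^i(C^p,\cH_{p,j})\Rightarrow H^{j-i}(\cM,\TT^{\otimes p})^*.$$
By Propositions \ref{pos} and \ref{van} the terms with $i>0$ vanish, and this proves (i).

\vskip .25cm
\noindent 2. Let $\x=(x,\dots,x)$. The bundle of polar parts is $R\Gamma_x(C,\ad)[1]$, the cohomology with supports at $x$, and its map to $\TT$ forgets the supports. Applying the K\"unneth formula with supports, and (\ref{tel}) for the representation $\cP^{\otimes p}$, we obtain
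$$A^{p,q}\cong H^{p+q}_{\x}(C^p,\cR).$$
Under this isomorphism and (\ref{kun}), $\lambda_x$ is again the map which forgets the supports. By local duality $A^{p,q}$ is the continuous dual of the completed stalk of $\cH_{p,q}$ at $\x$, and the transpose of $\lambda_x$ sends a section of $\cH_{p,q}$ to its formal germ there.

Take a non-zero section, and the smallest step in the filtration of Proposition \ref{filt} which contains it. Its image in the corresponding quotient is a non-zero section of a sum of line bundles on partial diagonals. Each partial diagonal is irreducible and passes through $\x$, so the formal germ at $\x$ is non-zero. The transpose is therefore injective, which proves (ii).

\vskip .25cm
\noindent 3. The quotients in the filtration have no higher cohomology. The trace of $\tau\in\Sigma_p$ on $H^0(C^p,\cH_{p,q})$ is thus a linear combination, with constant coefficients, of holomorphic Lefschetz numbers of permutations acting on line bundles $K^a(-b\delta)$ over $C^k$. The fixed locus of such a permutation is a product $C^l$. The Lefschetz formula expresses the number as the integral over $C^l$ of a polynomial in the classes $K_i$ and $\Delta_{ij}$, with coefficients independent of $C$. Each monomial integrates to zero or, up to sign, to a power of $2g-2$. So the character of $\Sigma_p$ is polynomial in $g$, and this gives (iii).

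\vskip .25cm
\noindent 4. Choose $m$ so that $V$ is annihilated by $z_1^m,\dots,z_p^m$, where $z_i$ acts on the $i$th factor of $\cP^{\otimes p}$. Then $V$ embeds in the dual of $\cH_{p,q}/(z_1^m,\dots,z_p^m)\cH_{p,q}$. Tensor $\cH_{p,q}$ with the Koszul complex $[\cO(-mx)\rightarrow\cO]^{\boxtimes p}$. The resulting complex has cohomology sheaves supported at $\x$, and its terms have no higher cohomology by Proposition \ref{van}. Hence $H^0(C^p,\cH_{p,q})$ surjects onto the above quotient, and $\lambda_x$ is injective on $V$.
\end{prf}

\begin{rmks}

\noindent 1. Taking alternating parts, $\lambda_x$ is a homomorphism of bigraded algebras from $H^*(G[[z]],\Lambda^*\cP)$ to $H^*(M,\Lambda^*T)$. The theorem says that, as the genus grows, it becomes surjective in each bidegree and no class remains in its kernel. In this sense the first algebra is the stable Hochschild cohomology of the moduli spaces.

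\noindent 2. By \cite{GL}, the only non-zero sheaf for $p=1$ is $\cH_{1,1}=K^2$. Here (i) becomes the isomorphism $H^1(M,T)\cong H^1(C,K^{-1})$ of \cite{NR}.
\end{rmks}

\section{Generators}
\subsection{The Schouten--Nijenhuis bracket}
The freedom to choose the point $x$ settles the second question of the Introduction.

\begin{prp}
Fix $G$ and $p$. If $\varepsilon(C)$ is sufficiently large, any two polyvector fields on $M$ of degree at most $p$ have zero Schouten--Nijenhuis bracket.
\end{prp}
\begin{prf}
Fields of degree zero are constants. By Theorem \ref{main} we may write two fields of positive degree as $\lambda_x(v)$ and $\lambda_y(w)$ with $x\ne y$. Let $\hat M\rightarrow M$ be the bundle of formal trivializations at $x$ and $y$. The Lie algebra $\g((z_x))\oplus\g((z_y))$ acts on $\hat M$ by regluing, and the vector field of an element projects to the class of its polar part in $H^1(C,\ad)$ (see \cite{BD}).

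Lift $v$ to $\hat v\in\Lambda^*\g((z_x))$ and $w$ to $\hat w\in\Lambda^*\g((z_y))$. These define multiderivations of the structure sheaf of $\hat M$, which restrict to $\lambda_x(v)$ and $\lambda_y(w)$ on local functions pulled back from $M$. The bracket is the graded commutator of multiderivations, so $[\lambda_x(v),\lambda_y(w)]$ is the restriction of $[\hat v,\hat w]$. This is zero because the two Lie algebras commute.
\end{prf}

\subsection{Trivector fields}
Let $\sigma(X,Y,Z)=B([X,Y],Z)$, which spans the invariant $3$-forms.

\begin{prp}
Fix $G$ and $k\ge1$, and let $\varepsilon(C)$ be sufficiently large. Then $H^0(M,T)$ and $H^0(M,\Lambda^2T)$ vanish, and {\rm (\ref{hit})} is an isomorphism $H^1(C,K^{-2})\cong H^0(M,\Lambda^3T)$. Furthermore
$$\dim H^0(M,\Lambda^{3k}T)=\frac{(5g)^k}{k!}+O(g^{k-1}),$$
and products of trivector fields span a subspace of codimension $O(g^{k-1})$.
\end{prp}
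\begin{prf}
1. The sheaf $\cH_{p,0}$ is the top cohomology of $\cD$. So its restriction to the small diagonal is $(\g^{\otimes p})_G\otimes K^p$, and over $U_\pi$ it is the external product of the sheaves $\cH_{s,0}$ for the blocks of $\pi$. In particular $\cH_{1,0}=0$, and for $p=2,3$ the support of $\cH_{p,0}$ is the small diagonal.

We claim that in these two cases the sheaf is annihilated by the ideal of that diagonal. Dually, we must show that for $v\in A^{p,0}$ the $G$-invariant tensors $v_i=z_iv$ are all equal. Invariance under $z\g$ says that $\sum_iX^{(i)}v_i=0$ for $X\in\g$, where $X^{(i)}$ acts on the $i$th factor. Hence $\sum_i\Omega_{ji}v_i=0$ for each $j$, where $\Omega_{ji}=\sum_aX_a^{(j)}X_a^{(i)}$ for an orthonormal basis $X_a$. Now $\Omega_{ii}$ is the Casimir constant $c\ne0$. For $i\ne j$ the operator $\Omega_{ij}$ acts on invariant tensors as $-c$ if $p=2$ and as $-c/2$ if $p=3$. In both cases the equations force the $v_i$ to be equal.

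So for $p\le3$ we have $\cH_{p,0}=(\g^{\otimes p})_G\otimes K^p$. Taking alternating parts in Theorem \ref{main}(i) gives the first assertions.

\vskip .25cm
\noindent 2. Let $p=3k$. For each partition $\pi$ into triples, restriction to $\Delta_\pi$ followed by $\sigma^{\otimes k}$ maps $\cH_{p,0}$ to $K^{(3,\dots,3)}$. Let $\phi$ be the sum of these maps. The alternating sections of its target form $\Lambda^kH^0(C,K^3)$, of dimension $\binom{5g-5}{k}$. On alternating sections $\phi$ is the transpose of the multiplication of trivector fields, as one sees by evaluating at $k$ distinct points. The kernel, image and cokernel of $\phi$ are positive, so they have no higher cohomology. It is therefore enough to show that the kernel and the cokernel each have $O(g^{k-1})$ independent alternating sections.

Apply Proposition \ref{filt} to both. By Riemann--Roch, a summand supported on a diagonal with $l$ blocks has $O(g^l)$ independent sections. The cokernel has support of dimension less than $k$. For the kernel, no block of size one occurs. If there is a block of size two, its transposition acts trivially on the summand by part 1, and the sign character does not appear. If there are $k$ blocks of size three, the generic fibre of the kernel contains no tensor which is alternating in each triple, and again the sign character does not appear. All other diagonals have fewer than $k$ blocks.
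\end{prf}

\subsection{Spinors}
We now construct invariants in $\Lambda^*\cP$ in large numbers. Let $N$ be the dimension of $G$, $r$ its rank, $h$ its dual Coxeter number and $\rho$ half the sum of the positive roots. Give $\g z^{-1-i}\subset\cP$ the {\it weight} $i$, so that weight counts derivatives of the Higgs fields.

In \cite{H2}, a differential $\theta$ defines an orthogonal bundle on $M$ whose fibre is the restriction of $\ad\otimes K$ to the zeros of $\theta$. We use the local model of this for $\theta=(z^4-t)dz$, namely
$$E_t=\g[z]/(z^4-t),\qquad (a,b)=\sum{\rm Res}\,\frac{B(a,b)\,dz}{z^4-t}.$$
In the basis $1,z,z^2,z^3$ the inner product does not depend on $t$. We therefore have a fixed spin module $S$, of dimension $2^{2N}$, on which $\g[z]$ acts through $\mathfrak{so}(E_t)$ by operators polynomial in $t$. Call this representation $S_t$. When $t\ne0$, $E_t$ is the orthogonal sum of four copies of $\g$. The spin representation of $\g$ is a multiple of the irreducible representation $V_\rho$, of dimension $2^{(N-r)/2}$ (see \cite{Kos}). So $S_t$ is then the sum of $2^{2r}$ copies of $V_\rho^{\otimes4}$, with $\g[z]$ acting by evaluation at the four roots of $z^4=t$. The invariants appear when these roots collide.

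\begin{prp}\label{spin}
There is a space $V$ of $G[[z]]$-invariants in $\Lambda^*\cP$, graded by degree and weight, such that
$$\dim V\ge2^r\prod_{\alpha>0}4\cos^2\frac{\pi(\rho,\alpha)}{2h}.$$
Its elements have degree at most $4N$ and weight at most $6N$, and involve only derivatives of order at most $2N+1$.
\end{prp}
\begin{prf}
1. Let $W=\g[z,z^{-1}]$ with the inner product ${\rm Res}\,B(a,b)dz$, and give $\g z^j$ the {\it energy} $-j-1/2$. The Lie algebra $\g[z]$ acts by derivations on the Clifford algebra $\Cl(W)$, and hence on the modules
$$F=\Cl(W)/\Cl(W)\g[z],\qquad F'=\Cl(W)/\Cl(W)z^2\g[z].$$
The first is the Fock space. The action on it extends to a unitary representation of the affine Lie algebra of level $h$ (see \cite{KP}), in which the vector $1$ generates the irreducible integrable vacuum module $L$.

The subspace of $F$ killed by Clifford multiplication by $z^2\g[z]$ is $\Lambda^*(\g z^{-1}\oplus\g z^{-2})$, and its energies lie between $0$ and $2N$. It is the spin module of $z^{-2}\g[z]/z^2\g[z]\cong E_0$. Since $\g[z]$ has no characters, its action on a spin module is determined by compatibility with Clifford multiplication. So this subspace is $S_0$.

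Clifford multiplication gives a $\g[z]$-equivariant map
\begin{equation}\label{hom}
F'\rightarrow\Hom(S_0,F).
\end{equation}
Put $W_-=z^{-3}\g[z^{-1}]$. As vector spaces $F'=\Lambda^*W_-\otimes\Cl(E_0)$ and $F=\Lambda^*W_-\otimes S_0$, while $\Cl(E_0)=\End S_0$. So (\ref{hom}) is an isomorphism, and $\Hom_{\g[z]}(S_0,L)$ is a space of invariants in $F'$, graded by energy.

The filtration of $F'$ by Clifford degree is preserved by $\g[z]$. The associated graded module is $\Lambda^*(W/z^2\g[z])$, which multiplication by $z^{-2}$ identifies with $\Lambda^*\cP$. Let $V$ be the associated graded space of $\Hom_{\g[z]}(S_0,L)$. It consists of invariants and has the same dimension.

\vskip .25cm
\noindent 2. Every non-zero $\g[z]$-submodule of $L$ contains a non-zero vector killed by $z\g[z]$, and hence contains the vacuum. So a non-zero homogeneous homomorphism $S_0\rightarrow L$ has energy at most zero. A vector of weight $i$ in $\cP$ has energy $i-3/2$, and a non-zero monomial has at most $N$ factors of each weight. The factors of weights $0$ and $1$ together contribute at least $-2N$, and $N$ factors of each of the weights $0,1,2,3$ contribute zero in total. A monomial of energy at most zero therefore has degree $p\le4N$, weight at most $3p/2\le6N$, and no factor of weight greater than $2N+1$. In particular $V$ is finite-dimensional.

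\vskip .25cm
\noindent 3. Let $L^\vee$ be the graded dual of $L$, which is the vacuum module of level $h$ attached to the point $z=\infty$. Let $Q$ be the $\C[t]$-module of coinvariants of $\g[z]$ in $S\otimes L^\vee\otimes\C[t]$, for the actions $S_t$. It is graded, with $\deg z=1$ and $\deg t=4$, and its degrees are bounded below. The graded dual of $Q/tQ$ is $\Hom_{\g[z]}(S_0,L)$. By the graded form of Nakayama's lemma, $Q$ is generated by $\dim V$ elements, and so
$$\dim V\ge\dim Q/(t-1)Q=2^{2r}\dim(V_\rho^{\otimes4}\otimes L^\vee)_{\g[z]}.$$

The last space is that of conformal blocks of level $h$ on the projective line, with four points labelled by $\rho$. By the Verlinde formula \cite{B} its dimension is
$$\frac1{(2h)^r\nu}\sum_\mu\prod_{\alpha>0}(2\sin u_{\mu\alpha})^2(2\cos u_{\mu\alpha})^4,\qquad u_{\mu\alpha}=\frac{\pi(\mu+\rho,\alpha)}{2h}.$$
Here $\mu$ runs over the dominant weights of level at most $h$, and $\nu$ is the index in the weight lattice of the lattice spanned by the long roots. The product of the factors $2\cos u_{\mu\alpha}$ is a value of the character of $V_\rho$. All terms are non-negative, and we keep only $\mu=0$. The Verlinde formula at level zero reads $\prod_{\alpha>0}(2\sin2u_{0\alpha})^2=h^r\nu$, so this term equals $2^{-r}\prod_{\alpha>0}(2\cos u_{0\alpha})^2$. The bound follows.
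\end{prf}

\subsection{New generators}
\begin{thm}\label{new}
Let $G$ be of classical type and of sufficiently large dimension $N$, and let $C$ be any curve of genus $g\ge4N+3$. Then $M$ carries at least $e^{2N/5}$ local polyvector fields of degree at most $4N$ which are linearly independent modulo Hitchin's algebra.
\end{thm}
\begin{prf}
1. We first estimate the dimension of the space $V$ of Proposition \ref{spin}. The numbers $y=(\rho,\alpha)/h$ lie between $0$ and $1-1/h$. For $SL(n)$ they are $(j-i)/n$ with $1\le i<j\le n$. For the other classical groups they are, apart from $O(r)$ of them, the sums and differences of $r$ equally spaced numbers which asymptotically fill $[0,1/2]$. In each case the limiting density is $2(1-y)$. The number of them in any interval of length $1/h$ is $O(r)$, so the integrable singularity of $\log\cos(\pi y/2)$ at $y=1$ does not affect the limit. There are $(N-r)/2$ positive roots, and hence
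$$\liminf_{N\rightarrow\infty}\frac{\log\dim V}{N}\ge\int_0^12(1-y)\log\left(2\cos\frac{\pi y}2\right)dy=\frac{7\zeta(3)}{2\pi^2}=0.426\dots$$
The integral is evaluated using $\log(2\cos(\pi y/2))=\sum_{j\ge1}(-1)^{j-1}\cos(j\pi y)/j$. Thus $\dim V\ge e^{0.42N}$ for large $N$.

\vskip .25cm
\noindent 2. Suppose that $v\in V$ and that $\lambda_x(v)$ lies in Hitchin's algebra. By Proposition \ref{compare}, the identity expressing this holds on the whole stack $\cM$. We may therefore evaluate it on the Higgs fields of any bundle, stable or not.

We use the trivial bundle, and put $Z=0$. If the determinant is non-trivial, we tensor with a line bundle to arrange that $\xi=\cO(-Z)$ with $Z$ effective of degree less than $n$, and use $\cO^{n-1}\oplus\cO(-Z)$. In either case the Higgs fields include $\g\otimes H^0(C,K(-Z))$, and $\dim H^0(C,K(-Z))\ge2N+2$. Take $x$ to be a general point. Then there are sections of $K(-Z)$ with expansions
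$$\omega_i=(z^i+O(z^{2N+2}))dz,\qquad 0\le i\le2N+1.$$
They identify $U=\bigoplus_i\g\,\omega_i$ with $\g[z]/z^{2N+2}$, and the restriction of $\lambda_x(v)$ to $U$ is $v$ itself.

Now let $\sigma$ be a primitive generator of degree $d$, and let $\beta\in H^0(C,K^d)^*$. The corresponding field (\ref{hit}) takes on $X_1\omega_{i_1},\dots,X_d\omega_{i_d}$ the value
$$\sigma(X_1,\dots,X_d)\,\beta(\omega_{i_1}\cdots\omega_{i_d}).$$
The second factor depends only on the partition $\kappa$ formed by the indices $i_1,\dots,i_d$. So the restriction of this field to $U$ is a linear combination of forms $\sigma_\kappa$, where $\sigma_\kappa$ takes the value $\sigma(X_1,\dots,X_d)$ if the indices form $\kappa$, and zero otherwise. The form $\sigma_\kappa$ has degree $d$ and weight $|\kappa|$. We conclude that $v$ is a linear combination of monomials in the $\sigma_\kappa$ whose degree and weight add up to at most $10N$.

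\vskip .25cm
\noindent 3. The forms $\sigma_\kappa$ have odd degree, and there are at most two primitive generators in each degree. For $0<s<1$ the number of such monomials is therefore at most
$$s^{-10N}\prod_{d\ge1}\prod_\kappa(1+s^{d+|\kappa|})^2.$$
The product, taken over all partitions $\kappa$, converges and does not depend on $G$. With $s=e^{-1/100}$ the bound is $c\,e^{N/10}$ for an absolute constant $c$. The image of $\lambda_x(V)$ modulo Hitchin's algebra thus has dimension at least $e^{0.42N}-c\,e^{N/10}$, which exceeds $e^{2N/5}$ for large $N$.
\end{prf}

\begin{rmks}

\noindent 1. Local fields depend only on the adjoint bundle. So the new fields are invariant under tensoring with line bundles of finite order, or more generally with principal bundles for the centre of $G$.

\noindent 2. Each derivative of a primitive form is a sum of forms $\sigma_\kappa$. The proof therefore also shows that, for classical groups of large rank, these derivatives do not generate $(\Lambda^*\cP)^{G[[z]]}$. We do not know a set of generators for this algebra. By Theorem \ref{main}, any such set would generate the polyvector fields of each given degree for a general curve of large genus.
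\end{rmks}

\end{document}
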